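# Symmetry Breaking Operators on Unitary Shimura Varieties and Subconvexity with Conductor Dropping

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(G,H)=({\rm U}(n+1),{\rm U}(n))$ be a pair of unitary groups over a totally real field, with $H$ anisotropic. Let $\pi,\sigma$ be automorphic representations of bounded level whose archimedean components are discrete series, with parameters of size $T$. We estimate the Petersson product of a form in $\sigma$ with the image of a form in $\pi$ under the symmetry breaking operator. When the parameters of $\pi$ stay away from the non-compact walls and one of them is isolated, we save $T^{-1/(8n+12)+\varepsilon}$ in the square of this product. As an application, we obtain subconvex bounds for $L(\frac12,\pi\times\sigma^\vee)$ in every rank and signature, in families where the conductor drops. For example, for holomorphic forms of scalar weights $\lambda$ and $\lambda+j$ on ${\rm U}(n,1)$ and ${\rm U}(n-1,1)$ with $j\asymp\lambda$, the conductor is of size $\lambda^{4n}$ and the central value is $O(\lambda^{n-1/(8n+12)+\varepsilon})$.

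*Key words:* weighted Bergman spaces; discrete series; symmetry breaking operators; Gan–Gross–Prasad periods; subconvexity

## 1 Introduction

In this article we bound the automorphic forms produced by symmetry breaking operators of large order. From this we deduce subconvex bounds for Rankin–Selberg $L$-functions on ${\rm GL}(n+1)\times{\rm GL}(n)$ whose conductor drops.

Let $G={\rm U}(p,q)$ and $H={\rm U}(p-1,q)$ with $p+q=n+1$. Then $(G,H\times{\rm U}(1))$ is a symmetric pair of holomorphic type. A holomorphic discrete series representation $\pi$ of $G$ restricts to a multiplicity-free sum of representations $\sigma$ of $H$ (see [Ko]). The projection $\mathcal F\colon\pi\to\sigma$ is a *symmetry breaking operator*, and its adjoint is a *holographic operator*. For representations of scalar type, Nakahama [N1, N2] studied such operators and found their norms by evaluating weighted Bergman inner products.

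For example, let $D\subset\mathbb C^n$ be the unit ball and let $D_1=D\cap\{z_n=0\}$. In the weighted Bergman space $\mathcal H_\lambda(D)$ we have $\|z_n^j\|_\lambda^2=j!/(\lambda)_j$, and the projection onto the summand $\mathcal H_{\lambda+j}(D_1)$ is
$$
\mathcal F\colon\ \sum_{l\ge0}f_l(z_1,\dots,z_{n-1})z_n^l\longmapsto\Big(\frac{j!}{(\lambda)_j}\Big)^{1/2}f_j. \tag{1.1}
$$

Operators of this kind send modular forms to modular forms. If $f$ and $g$ are Hecke eigenforms on $G$ and $H$, the Petersson product of $\mathcal Ff$ and $g$ is a Gan–Gross–Prasad period $P(\pi,\sigma)$. By the Ichino–Ikeda formula [BPCZ], its square is essentially the central value $L(\frac12,\pi\times\sigma^\vee)$.

Next we recall what is known about the size of this value. Let $x_1,\dots,x_{n+1}$ and $y_1,\dots,y_n$ be the archimedean parameters of $\pi$ and $\sigma$, of size $T$. When the other local data are bounded, the analytic conductor is
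$$
\mathcal C\asymp\prod_{a,b}(1+|x_a-y_b|)^2,
$$
and the convexity bound is $\mathcal C^{1/4+\varepsilon}$. The conductor is said to *drop* if some of these factors are much smaller than $T$.

Nelson [Ne] proved a subconvex bound when *all* the differences $x_a-y_b$ have size $T$. Marshall [Ma] and Hu–Nelson [HN] proved $p$-adic analogues, again without conductor dropping. Hu and Nelson [HN, Section 1.4] record as an open problem the proof of a genuine subconvex bound on ${\rm GL}(3)$ or higher in any case where the conductor drops. Holomorphic forms of scalar weight are an extreme instance. The parameters of $\pi$ cluster, and the branching law forces those of $\sigma$ into the same clusters. For $n=2$, Michel–Ramakrishnan–Yang [MRY] evaluated moments for holomorphic forms with dropping conductor and obtained non-vanishing results.

Here we treat discrete series in any signature, holomorphic or not. We assume that the parameters of $\pi$ stay away from the non-compact walls, and that *one* of them is far from all the other parameters of $\pi$ and $\sigma$. Writing $d(\cdot)$ for the formal degree, we prove
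$$
|P(\pi,\sigma)|^2\ll\frac{d(\pi)}{d(\sigma)}\,T^{-\frac1{8n+12}}\log T,\qquad
L(\tfrac12,\pi\times\sigma^\vee)\ll d(\pi)\,T^{-\frac1{8n+12}+\varepsilon}
$$
(Theorems 4.1 and 5.1). The second bound is subconvex whenever $d(\pi)\ll\mathcal C^{1/4}$. On ${\rm U}(n,1)$ this covers holomorphic families whose conductor has any order of magnitude between $T^{4n}$ and the maximum $T^{2n(n+1)}$ (Section 6). Where our hypotheses overlap with those of [Ne], the saving obtained there is $T^{-\delta}$ with $1/\delta$ about $4n^3$.

The proof applies the holographic operator to a form in $\sigma$. The resulting function on $G$ has much of its norm on a thin tube (Proposition 3.1), which in the example (1.1) is a shell around $D_1$. We cut the function off to this tube and amplify its Poincaré series. The translates of the tube overlap it very little, because two circles of different radii in the plane cannot stay close (Proposition 3.4).

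Several ideas are taken from earlier work. The amplifier is of the type used by Iwaniec–Sarnak [IS]. Amplifying a relative trace formula, and treating the off-diagonal terms by Cauchy–Schwarz and an average over a stabilizer, is due to Marshall [Ma]. Averaging over the center of $H$ is due to Nelson [Ne]. Lemma 3.2 is an elementary case of the microlocalization of Nelson–Venkatesh [NV]. The new ingredient is the tube attached to a single isolated parameter. It replaces the stability condition and the transversality theorem of [Ne].

Section 2 fixes notation and collects standard facts. The two local estimates are proved in Section 3. They are applied to periods in Section 4 and to $L$-values in Section 5. Section 6 works out the holomorphic cases and lists what is not covered.

## 2 Preliminaries

Throughout, $N=n+1\ge2$ and $\kappa\ge1$ are fixed. Implied constants may depend on $N$, $\kappa$, $\varepsilon$ and the fixed global data of Section 2.2, but not on the representations.

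### 2.1 Discrete series and symmetry breaking operators

We give $\mathbb C^N$ a Hermitian form with an orthogonal basis $e_1,\dots,e_N$, where $(e_a,e_a)=\epsilon_a=\pm1$ and $\epsilon_N=1$. Let $G$ be its unitary group, $H$ the stabilizer of $e_N$, and $K=G\cap{\rm U}(N)$. Definite forms are allowed, and then every irreducible representation counts as a discrete series.

A discrete series representation $\pi$ of $G$ has a Harish-Chandra parameter $x=(x_1,\dots,x_N)$ with respect to the diagonal torus. The $x_a$ are distinct elements of $\frac12\mathbb Z$. We use the following facts (see [Kn]):

- the infinitesimal character of $\pi$ is $x$;
- the lowest $K$-type has highest weight $\Lambda=x+O(1)$;
- $d(\pi)$ is a fixed multiple of $\prod_{a<a'}|x_a-x_{a'}|$.

Let $w_0$ be a unit highest weight vector of the lowest $K$-type.

Let $\sigma$ be a discrete series representation of $H$ with parameter $(y_1,\dots,y_n)$. We call $(\pi,\sigma)$ a *branching pair* if there is an isometric $H$-embedding $\iota\colon\sigma\to\pi$, and we put $\mathcal F:=\iota^*$. Such pairs are described by interlacing conditions in [He]. The operator $\mathcal F$ maps smooth vectors continuously to smooth vectors. By multiplicity one [SZ], every continuous $H$-invariant sesquilinear form on $\pi^\infty\times\sigma^\infty$ is a multiple of $\langle\mathcal Fw,u\rangle$.

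**Lemma 2.1.** *For $w\in\pi$ we have*
$$
\int_{H\backslash G}\|\mathcal F\pi(g)w\|^2\,dg=\frac{d(\sigma)}{d(\pi)}\|w\|^2.
$$

*Proof.* Take a unit vector $u\in\sigma$. Schur orthogonality on $G$, and then on $H$, gives
$$
\frac{\|w\|^2}{d(\pi)}=\int_{H\backslash G}\int_H|\langle\sigma(h)\mathcal F\pi(g)w,u\rangle|^2\,dh\,dg=\frac1{d(\sigma)}\int_{H\backslash G}\|\mathcal F\pi(g)w\|^2\,dg.\qquad\square
$$

Let $T$ be $1$ plus the diameter of the set $\{x_a\}\cup\{y_b\}$. We consider two conditions on a branching pair.

- **(H1)** $|x_a-x_{a'}|\ge T/\kappa$ whenever $\epsilon_a\ne\epsilon_{a'}$.
- **(H2)** There is an index $i$ such that $|x_i-x_a|\ge T/\kappa$ for all $a\ne i$, and $|x_i-y_b|\ge T/\kappa$ for all $b$.

### 2.2 Automorphic forms and periods

Let $E$ be a totally imaginary quadratic extension of a totally real field $F$. Let $V$ be a non-degenerate Hermitian space of dimension $N$ over $E$. We fix $e\in V$ with $(e,e)=1$, and **assume that $W:=e^\perp$ is anisotropic**.

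In the global setting $G={\rm U}(V)$, $H={\rm U}(W)$, and $Z$ is the center of $G$. We write $[G]=G(F)\backslash G(\mathbb A)$, and similarly for $H$. Then $[H]$ is compact. At each archimedean place we use coordinates as in Section 2.1, with $e_N=e$.

We fix a lattice in $V$ of the form $\mathcal O_Ee\oplus(\text{a lattice in }W)$. Let $S$ be a non-empty finite set of finite places, outside which $E/F$ is unramified and the lattice is self-dual. We fix a compact open subgroup $K_f=\prod K_v\subset G(\mathbb A_f)$ such that $K_v$ is the stabilizer of the lattice for $v\notin S$. Haar measures give volume $1$ to $K_v$ and $K_v\cap H(F_v)$.

The regular function
$$
t(g):=(ge,e)(g^{-1}e,e)
$$
on $G$ is left and right $H$-invariant. At an archimedean place it equals $|g_{NN}|^2$. For $\gamma\in G(F)$, the vector $\gamma e-(\gamma e,e)e\in W$ has norm $1-t(\gamma)$. Since $W$ is anisotropic, we get
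$$
t(\gamma)=1\iff\gamma\in Z(F)H(F). \tag{2.1}
$$
As $t(1)=1$, we may shrink $K_{v_1}$ at one place $v_1\in S$ so that
$$
t\text{ has no zero on }K_{v_1}. \tag{2.2}
$$
This changes the normalization of measures only by a constant.

Let $\pi\subset L^2([G])$ and $\sigma\subset L^2([H])$ be irreducible, and suppose that $(\pi_v,\sigma_v)$ is a branching pair for all $v\mid\infty$. Suppose also that we are given unit vectors $\phi_f\in\pi_f$ and $\psi_f\in\sigma_f$, fixed by $K_f$ and $K_f\cap H(\mathbb A_f)$ respectively. For smooth $w\in\pi_\infty$ and $u\in\sigma_\infty$ we put $\phi_w=w\otimes\phi_f$ and $\psi_u=u\otimes\psi_f$. By multiplicity one there is a number $P(\pi,\sigma)$ such that
$$
\int_{[H]}\phi_w(h)\overline{\psi_u(h)}\,dh=P(\pi,\sigma)\,\langle\mathcal Fw,u\rangle. \tag{2.3}
$$
Here $\mathcal F$ is the tensor product of the local operators.

### 2.3 Hecke operators

Let $\mathfrak p\notin S$ be a prime of norm $\ell$ which splits in $E$, with uniformizer $\varpi$. Then $G(F_{\mathfrak p})={\rm GL}_N(F_{\mathfrak p})$, the group $H(F_{\mathfrak p})$ is the upper left ${\rm GL}_n$, and $t(g)=g_{NN}(g^{-1})_{NN}$.

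For a dominant $\mu\in\mathbb Z^N$, let $\langle\mu,\rho\rangle=\frac12\sum_{a<a'}|\mu_a-\mu_{a'}|$. Let $\tau_\mu$ be $\ell^{-\langle\mu,\rho\rangle}$ times the characteristic function of $K_{\mathfrak p}\varpi^\mu K_{\mathfrak p}$. Then $\|\tau_\mu\|_1\ll_\mu\ell^{\langle\mu,\rho\rangle}$. The Satake transform of $\tau_\mu$ is the Hall–Littlewood polynomial with parameter $\ell^{-1}$ [Mac, Chapter V]. In particular, its eigenvalue on a tempered representation is $O_\mu(1)$, and the structure constants of the $\tau_\mu$ are bounded independently of $\ell$.

We write $\Phi^*(g)=\overline{\Phi(g^{-1})}$. For a spherical Hecke function $\Phi$ and the spherical unit vector $\psi_{\mathfrak p}\in\sigma_{\mathfrak p}$, we put
$$
J(\Phi):=\sum_{z\in Z(F_{\mathfrak p})/(Z(F_{\mathfrak p})\cap K_{\mathfrak p})}\Big|\int_{H(F_{\mathfrak p})}\Phi(z^{-1}h)\langle\sigma_{\mathfrak p}(h)\psi_{\mathfrak p},\psi_{\mathfrak p}\rangle\,dh\Big|.
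$$

**Lemma 2.2.**

1. *For $\mu=(1,0,\dots,0)$ or for $\mu=(1,0,\dots,0,-1)$, the eigenvalue of $\tau_\mu$ on $\pi_{\mathfrak p}$ has absolute value at least $\frac12$.*
2. *Let $\sigma_{\mathfrak p}$ be tempered and let $\mu$ be non-constant. Then $J(\tau_\mu)$ and $J(\tau_\mu^*)$ are $O_\mu(\ell^{-1/2})$, and $J(\tau_\mu*\tau_\mu^*)=O_\mu(1)$.*

*Proof.* (1) Denote the two operators by $\tau$ and $\tau'$. Then
$$
\tau*\tau^*=\tau'+(1+\ell^{-1}+\dots+\ell^{-n})\tau_0.
$$
Since $\pi_{\mathfrak p}$ is unitary, an eigenvalue of $\tau$ of absolute value less than $\frac12$ forces an eigenvalue of $\tau'$ below $-\frac34$.

(2) Let $h$ lie in the double coset of $\varpi^\nu$ in ${\rm GL}_n$. Then $\varpi^ch$ lies in the support of $\tau_\mu$ exactly when $(\nu_1+c,\dots,\nu_n+c,c)$ is a permutation of $\mu$. There are at most $N$ such pairs $(\nu,c)$ with $\nu$ dominant. For each of them,
$$
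\langle\mu,\rho\rangle=\langle\nu,\rho_H\rangle+\tfrac12\sum_b|\nu_b|.
$$
By temperedness, its contribution to $J(\tau_\mu)$ is $O(\ell^{-\frac12\sum|\nu_b|})$. This is always $O(1)$, and it is $O(\ell^{-1/2})$ if $\mu$ is non-constant, since then $\nu\ne0$. The function $\tau_\mu^*$ has the same form. Finally, $\tau_\mu*\tau_\mu^*$ is a combination, with bounded coefficients, of a fixed finite set of the $\tau_{\mu'}$. $\square$

## 3 Key estimates

In this section $G$, $H$ and the branching pair $(\pi,\sigma)$ are as in Section 2.1. By Lemma 2.1,
$$
dm(g):=\frac{d(\pi)}{d(\sigma)}\|\mathcal F\pi(g)w_0\|^2\,dg
$$
is a probability measure on $H\backslash G$. In the example (1.1) it describes the distribution of the weighted Bergman norm of $z_n^j$.

We put
$$
r_a(g):=|g_{Na}|^2,\qquad r(g):=\sum_ar_a(g).
$$
These are functions on $H\backslash G$, and $r$ is proper there. Since $(g^{-1})_{aN}=\epsilon_a\overline{g_{Na}}$, we have
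$$
\sum_a\epsilon_ar_a=1,\qquad r=1+2\sum_{\epsilon_a=-1}r_a. \tag{3.1}
$$

### 3.1 Concentration on a tube

**Proposition 3.1.** *There is a constant $c_0$, depending only on $N$ and $\kappa$, with the following properties.*

1. *Under* (H1), *the set $\mathcal T=\{g\mid r(g)\le c_0\}$ satisfies $m(H\backslash\mathcal T)\ge\frac12$.*
2. *Under* (H1) *and* (H2), *the same holds for*
$$
\mathcal T=\{g\mid r(g)\le c_0,\ |r_i(g)-R|\le c_0T^{-1/2}\},\qquad R:=\frac{\prod_b|x_i-y_b|}{\prod_{a\ne i}|x_i-x_a|}\in[\kappa^{-n},\kappa^n].
$$

Twisting $\pi$ and $\sigma$ by the same power of the determinant shifts all parameters equally and does not change $m$. So we may assume $|x_a|,|y_b|\le T$.

We identify $S(\mathfrak g^{\mathbb C})$ with the polynomials in $\xi\in M(N,\mathbb C)$ by $X\mapsto\operatorname{tr}(X\xi)$. Let $\widehat Q\in\mathcal U(\mathfrak g^{\mathbb C})$ be the symmetrization of a polynomial $Q$. We regard $x$ as a diagonal matrix.

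**Lemma 3.2.** *If $Q$ is homogeneous of degree $k$, then*
$$
\|\widehat Qw_0-Q(x)w_0\|\ll_QT^{k-1/2}.
$$

*Proof.* Let $\pi_{[l]}$ be the span of the vectors of weight $\Lambda''$ in a $K$-type of highest weight $\Lambda'$, where both $\Lambda'$ and $\Lambda''$ are within $\ell^1$-distance $2l$ of $\Lambda$. Then $w_0\in\pi_{[0]}$ and $\mathfrak g^{\mathbb C}\pi_{[l]}\subset\pi_{[l+1]}$.

The matrix units satisfy $E_{ab}^*=\epsilon_a\epsilon_bE_{ba}$ on $\pi$. Consider the Casimir elements $\Omega_G=\sum_{a,b}E_{ab}E_{ba}$ and $\Omega_K=\sum_{\epsilon_a=\epsilon_b}E_{ab}E_{ba}$. We have
$$
\sum_{a\ne b}E_{ab}^*E_{ab}=2\Omega_K-\Omega_G-\sum_aE_{aa}^2.
$$
The subspaces of $\pi_{[l]}$ indexed by $(\Lambda',\Lambda'')$ are mutually orthogonal. On each of them, $\Omega_K$, $\Omega_G$ and $\sum E_{aa}^2$ act by scalars of the form $\sum_ax_a^2+O_l(T)$. Hence the right side is $O_l(T)$ on $\pi_{[l]}$.

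It follows that every $E_{ab}-\delta_{ab}x_a$ has norm $O_l(T^{1/2})$ on $\pi_{[l]}$. In particular, $E_{ab}$ has norm $O_l(T)$ there. In a monomial of degree $k$ applied to $w_0$, we now replace the factors $E_{ab}$ by $\delta_{ab}x_a$ one at a time, from the right. Each step costs $O(T^{k-1/2})$. $\square$

Next we define functions $\Delta_k$ on $H\backslash G$ by
$$
\Delta(g,z):=\sum_a\epsilon_ar_a(g)\prod_{a'\ne a}(z-x_{a'})-\prod_b(z-y_b)=\sum_{k=1}^n\Delta_k(g)z^{n-k}.
$$
The term $z^n$ cancels by (3.1).

**Lemma 3.3.** *For $1\le k\le n$ we have*
$$
\int_{H\backslash G}|\Delta_k|^2r^{-2}\,dm\ll T^{2k-1}.
$$

*Proof.* Write the adjugate matrix of $z-\xi$ as $\sum_kz^{n-k}B_k(\xi)$. Then $B_k$ is homogeneous of degree $k$, and $B_k(g\xi g^{-1})=gB_k(\xi)g^{-1}$.

The $(N,N)$ entry of the adjugate is the characteristic polynomial of the upper left $n\times n$ block of $\xi$. So the symmetrization $D_k$ of $(B_k)_{NN}$ lies in the center of $\mathcal U(\mathfrak h^{\mathbb C})$. By the Harish-Chandra isomorphism, it acts on $\sigma$ by $s_k+O(T^{k-1})$, where $\prod_b(z-y_b)=\sum_ks_kz^{n-k}$.

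Symmetrization commutes with the adjoint action, so
$$
\operatorname{Ad}(g^{-1})D_k=\sum_{a,b}\epsilon_b\,g_{Na}\overline{g_{Nb}}\ \widehat{(B_k)_{ab}}.
$$
By Lemma 3.2, $\widehat{(B_k)_{ab}}\,w_0=B_k(x)_{ab}\,w_0+w_{ab}$ with $\|w_{ab}\|\ll T^{k-1/2}$. The vectors $w_{ab}$ do not depend on $g$.

The matrix $B_k(x)$ is diagonal, and $\sum_a\epsilon_ar_aB_k(x)_{aa}=\Delta_k+s_k$. Therefore the identity
$$
\sigma(D_k)\mathcal F\pi(g)w_0=\mathcal F\pi(g)\,(\operatorname{Ad}(g^{-1})D_k)w_0
$$
becomes
$$
\big(\Delta_k(g)+O(T^{k-1})\big)\mathcal F\pi(g)w_0=-\sum_{a,b}\epsilon_b\,g_{Na}\overline{g_{Nb}}\ \mathcal F\pi(g)w_{ab}.
$$
We divide by $r(g)$, which is at least $1$ and at least $|g_{Na}g_{Nb}|$. The claim follows by integrating the squared norm and applying Lemma 2.1 to $w_0$ and to the $w_{ab}$. $\square$

*Proof of Proposition 3.1.* By Lemma 3.3 and Chebyshev's inequality, there is a set of $m$-measure at least $\frac12$ on which
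$$
|\Delta(g,z)|\ll r(g)\,T^{n-1/2}\qquad(|z|\le2T). \tag{3.2}
$$
Let $g$ belong to this set.

Let $U$ be the union of the discs of radius $T/2\kappa$ centered at the $x_a$ with $\epsilon_a=-1$. By (H1), it contains no $x_a$ with $\epsilon_a=1$. Its boundary has length $O(T)$, lies in $|z|\le2T$, and stays at distance at least $T/2\kappa$ from every $x_a$. The residue theorem gives
$$
\sum_{\epsilon_a=-1}r_a(g)=-\frac1{2\pi\sqrt{-1}}\int_{\partial U}\frac{\Delta(g,z)+\prod_b(z-y_b)}{\prod_a(z-x_a)}\,dz\ll r(g)T^{-1/2}+1.
$$
By (3.1), this implies $r(g)\ll1$ once $T\ge T_0(N,\kappa)$, which proves (1) for such $T$.

Under (H2), we put $z=x_i$ in (3.2) and divide by $\prod_{a\ne i}(x_i-x_a)$, whose absolute value is $\asymp T^n$. This gives $|r_i(g)-R|\ll T^{-1/2}$, and proves (2) for $T\ge T_0$.

For $T<T_0$ there are finitely many pairs up to twist, and both statements hold after enlarging $c_0$. $\square$

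### 3.2 Overlap of a tube with its translates

Let $c_\theta=\operatorname{diag}(1,\dots,1,e^{\sqrt{-1}\theta})$. The sets $\mathcal T$ are stable under left multiplication by $H$, by the center of $G$, and by $c_\theta$.

**Proposition 3.4.** *Let $\mathcal T$ be as in Proposition 3.1(2), and let $g\in\mathcal T$. Let $\gamma\in G$, and suppose that $t=|\gamma_{NN}|^2$ satisfies $0<t\le c_1$ and $t\ne1$. Then*
$$
\operatorname{meas}\{\theta\in[0,2\pi]\mid\gamma c_\theta g\in\mathcal T\}\ll_{c_1}T^{-1/4}\big(\sqrt t\,|1-t|\big)^{-1/2}.
$$

*Proof.* Put $\varrho=c_0T^{-1/2}$ and $\eta=\sqrt t\,|1-t|$. We may assume that $\varrho/\eta$ is smaller than any given constant, since otherwise the claim is trivial. We have
$$
(\gamma c_\theta g)_{Ni}=\gamma_{NN}g_{Ni}\,e^{\sqrt{-1}\theta}+\zeta,
$$
where $\zeta$ does not depend on $\theta$, and $|g_{Ni}|=\sqrt R+O(\varrho)$.

If the set is not empty, then the left side has absolute value $\sqrt R+O(\varrho)$ for some $\theta$. The triangle inequality then gives
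$$
|\zeta|\ge\sqrt R\,|1-\sqrt t|-O(\varrho)\gg|1-t|.
$$
Hence $r_i(\gamma c_\theta g)=\alpha+\beta\cos(\theta+\theta_0)$, with $\beta=2\sqrt t\,|g_{Ni}\zeta|\gg\eta$.

For $\theta$ in our set, the cosine lies in a fixed interval of length $2\varrho/\beta$. Such $\theta$ have measure $O((\varrho/\beta)^{1/2})$. $\square$

## 4 Estimate of periods

### 4.1 Main theorem

We return to the setting of Section 2.2. Let $T_v$ be the number $T$ attached to $(\pi_v,\sigma_v)$, and let $d(\pi_\infty)$ and $d(\sigma_\infty)$ be the products of the local formal degrees.

**Theorem 4.1.** *Suppose that* (H1) *holds at every archimedean place, and that* (H2) *holds at one archimedean place $v_0$. Suppose also that $\sigma_{\mathfrak p}$ is tempered at every split prime $\mathfrak p\notin S$. Then, with $T=T_{v_0}$,*
$$
|P(\pi,\sigma)|^2\ll\frac{d(\pi_\infty)}{d(\sigma_\infty)}\,T^{-\frac1{8n+12}}\log T.
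$$

The weights may vary at all archimedean places at once. Condition (H1) is empty at the definite places.

### 4.2 A truncated holographic transform

For $v\mid\infty$, let $\mathcal T_v$ be the set in Proposition 3.1, using part (2) at $v_0$ and part (1) elsewhere. We put
$$
\mathcal T=\prod_{v\mid\infty}\mathcal T_v,\qquad\mathcal S=\mathcal T\times H(\mathbb A_f)K_f,\qquad X=H(F)\backslash G(\mathbb A).
$$
Let $w_0\in\pi_\infty$ be the product of the local vectors $w_0$, and let $\phi=\phi_{w_0}$. For $g\in G(F_\infty)$ we write $u(g)=\mathcal F\pi_\infty(g)w_0$.

We define a function $\Xi$ on $G(\mathbb A)$, zero outside $\mathcal S$, by
$$
\Xi(hgk):=\psi_{u(g)}(h)\qquad(h\in H(\mathbb A),\ g\in\mathcal T,\ k\in K_f).
$$
It is well defined because $\mathcal F$ is $H(F_\infty)$-equivariant and $\psi_f$ is fixed by $K_f\cap H(\mathbb A_f)$. It is left $H(F)$-invariant.

Since $[H]$ is compact and $r$ is proper, there is a compact set $\Omega\subset G(\mathbb A)$, independent of the representations, with $\mathcal S\subset H(F)\Omega$. So $\Xi$ is a bounded, compactly supported function on $X$. We take $\Omega$ stable under left multiplication by the circle $c_\theta\in G(F_{v_0})$.

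Let $M=\int_{H(F_\infty)\backslash\mathcal T}\|u(g)\|^2\,dg$. We integrate first over $[H]$, and use (2.3) and Proposition 3.1. This gives
$$
\int_X|\Xi|^2=M,\qquad\int_X\phi\,\overline\Xi=P(\pi,\sigma)M,\qquad M\ge2^{-[F:\mathbb Q]}\,\frac{d(\sigma_\infty)}{d(\pi_\infty)}. \tag{4.1}
$$

### 4.3 Amplification

Let $L\ge L_0$, with $L_0$ a large constant. Let $\mathcal L$ be the set of split primes $\mathfrak p\notin S$ with norm in $[L,2L]$, so that $\#\mathcal L\asymp L/\log L$.

For $\mathfrak p\in\mathcal L$ we take the operator from Lemma 2.2(1), and multiply it by a scalar of absolute value $1$ to make its eigenvalue positive. Let $A_{\mathfrak p}$ be its tensor product with the characteristic functions of $K_v$ for the finite places $v\ne\mathfrak p$. We put
$$
A=\sum_{\mathfrak p\in\mathcal L}A_{\mathfrak p},\qquad\Phi=A*A^*.
$$
Then $A$ acts on $\phi$ by a number at least $\#\mathcal L/2$, and
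$$
\|\Phi\|_1\ll(\#\mathcal L)^2L^{2n}. \tag{4.2}
$$

Consider the Poincaré series $\Theta(g)=\sum_{\gamma\in H(F)\backslash G(F)}\Xi(\gamma g)$, which is bounded and compactly supported on $[G]$. By (4.1), $\langle\phi,\Theta\rangle=P(\pi,\sigma)M$. Hence the Cauchy–Schwarz inequality gives
$$
\tfrac14(\#\mathcal L)^2|P(\pi,\sigma)|^2M^2\le|\langle\phi,A^*\Theta\rangle|^2\le\langle\Phi\Theta,\Theta\rangle, \tag{4.3}
$$
where Hecke functions act by right convolution. By unfolding,
$$
\langle\Phi\Theta,\Theta\rangle=\int_X\ \sum_{\gamma\in H(F)\backslash G(F)}\ \int_{G(\mathbb A_f)}\Phi(s)\,\Xi(\gamma gs)\,\overline{\Xi(g)}\,ds\,dg=I_0+I_1.
$$
Here $I_0$ is the part with $\gamma\in Z(F)H(F)$, and $I_1$ is the rest.

**Lemma 4.2.** *We have $|I_0|\ll M\,\#\mathcal L$.*

*Proof.* The cosets in $I_0$ are represented by the elements $z\in Z(F)$. The function $\Xi$ transforms under $Z(F_\infty)$ by the central character $\omega$ of $\pi_\infty$. Inserting the definition of $\Xi$, we find
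$$
I_0=M\sum_{z\in Z(F)}\omega(z_\infty)\int_{H(\mathbb A_f)}\Phi(z_f^{-1}h)\,\langle\sigma_f(h)\psi_f,\psi_f\rangle\,dh.
$$

Consider the term $A_{\mathfrak p}*A_{\mathfrak q}^*$ of $\Phi$. At a finite place $v\ne\mathfrak p,\mathfrak q$, the operator $\int\mathbf 1_{K_v}(z^{-1}h)\sigma_v(h)\,dh$ has norm at most $1$. It vanishes unless $z$ is a unit above $v$, because $z^{-1}$ is an eigenvalue of $z^{-1}h$.

An element of $Z(F)$ has absolute value $1$ at every archimedean place. It is therefore determined by its valuations, up to the roots of unity in $E$. So the sum over $z$ is bounded by a constant times the product of the local sums $J$ at $\mathfrak p$ and $\mathfrak q$.

By Lemma 2.2(2), this is $O(L^{-1})$ for $\mathfrak p\ne\mathfrak q$, and $O(1)$ for $\mathfrak p=\mathfrak q$. The total is $O\big((\#\mathcal L)^2L^{-1}+\#\mathcal L\big)=O(\#\mathcal L)$. $\square$

**Lemma 4.3.** *We have $|I_1|\ll M(\#\mathcal L)^2L^{2n+2}T^{-1/4}$.*

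*Proof.* Let $\mathcal N(g,s)$ be the number of cosets $H(F)\gamma\not\subset Z(F)H(F)$ with $\gamma gs\in\mathcal S$. Where both $g$ and $\gamma gs$ lie in $\mathcal S$, we use
$$
|\Xi(\gamma gs)\Xi(g)|\le\tfrac12|\Xi(\gamma gs)|^2+\tfrac12|\Xi(g)|^2.
$$
Since $|\Phi(s^{-1})|=|\Phi(s)|$, the substitution $(\gamma,g,s)\mapsto(\gamma^{-1},\gamma gs,s^{-1})$ shows that the two terms contribute equally. Hence
$$
|I_1|\le\int_X|\Xi(g)|^2\int_{G(\mathbb A_f)}|\Phi(s)|\,\mathcal N(g,s)\,ds\,dg.
$$

The circle $c_\theta\in G(F_{v_0})$ commutes with $H(\mathbb A)$, so it acts on $X$ from the left and preserves the measure. Each $c_\theta$ is a product of central elements of $G(F_{v_0})$ and $H(F_{v_0})$, so it also preserves $|\Xi|$. We may therefore replace $\mathcal N(g,s)$ by the average of $\mathcal N(c_\theta g,s)$ over $\theta$. By (4.1) and (4.2), it suffices to show
$$
\int_0^{2\pi}\mathcal N(c_\theta g,s)\,d\theta\ll L^2T^{-1/4}\qquad(g\in\Omega\cap\mathcal S,\ s\in\operatorname{supp}\Phi). \tag{4.4}
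$$

We fix such $g$ and $s$. A coset which contributes for some $\theta$ has a representative $\gamma\in\Omega s^{-1}g^{-1}c_\theta^{-1}$. Its archimedean components are bounded. For two such representatives $\gamma,\gamma'$ we have
$$
\gamma'\gamma^{-1}\in\Omega\,g^{-1}c_{\theta-\theta'}\,g\,\Omega^{-1},
$$
because $s$ commutes with archimedean elements. This lies in a fixed compact set, so only $O(1)$ cosets contribute.

Let $\gamma$ be one of them, and put $t=t(\gamma)\in F$. We have
$$
\gamma_f\in H(\mathbb A_f)\,K_f\,s^{-1}K_f\,H(\mathbb A_f).
$$
By (2.1) and (2.2), $t\ne0,1$.

If $g'$ lies in the support of either operator of Lemma 2.2(1), then $\varpi g'$ and $\varpi g'^{-1}$ are integral. Since $t$ is $H$-bi-invariant, it follows that
$$
\prod_{v\nmid\infty}\max(1,|t|_v)\ll L^4.
$$
Also $t$ is bounded at all archimedean places. The product formula, applied to $t$ and to $1-t$, gives $|t|_{v_0}\gg L^{-4}$ and $|1-t|_{v_0}\gg L^{-4}$. One of these two numbers is at least $\frac12$. Hence $\sqrt t\,|1-t|\gg L^{-4}$ at $v_0$.

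By Proposition 3.4, this $\gamma$ contributes only for $\theta$ in a set of measure $O(L^2T^{-1/4})$. This proves (4.4). $\square$

*Proof of Theorem 4.1.* By (4.3) and the two lemmas,
$$
|P(\pi,\sigma)|^2\ll M^{-1}\big(L^{-1}\log L+L^{2n+2}T^{-1/4}\big).
$$
We take $L=L_0T^{1/(8n+12)}$ and use the lower bound for $M$ in (4.1). $\square$

## 5 Central $L$-values

From now on $\pi$ and $\sigma$ are cuspidal and tempered at every place, and $\phi_f$, $\psi_f$ are tensor products of local unit vectors. Let $L(s,\pi\times\sigma^\vee)$ be the finite part of the Rankin–Selberg $L$-function of their base changes to ${\rm GL}_{n+1}(\mathbb A_E)$ and ${\rm GL}_n(\mathbb A_E)$. We put
$$
\alpha_v(w,u):=\int_{H(F_v)}\langle\pi_v(h)w,w\rangle\,\overline{\langle\sigma_v(h)u,u\rangle}\,dh.
$$

We use the Ichino–Ikeda formula of Beuzart-Plessis–Chaudouard–Zydor [BPCZ, Section 1.1.6]. For factorizable $w$ and $u$ it reads
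$$
\Big|\int_{[H]}\phi_w\overline{\psi_u}\Big|^2=c\,\frac{L^S(\frac12,\pi\times\sigma^\vee)}{L^S(1,\pi,\operatorname{Ad})\,L^S(1,\sigma,\operatorname{Ad})}\prod_{v\mid\infty}\alpha_v(w_v,u_v)\prod_{v\in S}\alpha_v(\phi_v,\psi_v). \tag{5.1}
$$
Here $L^S$ omits $S$ and the archimedean places, and $c$ belongs to a fixed finite set of positive numbers.

We impose the following condition at the bad primes.

- **(H3)** For $v\in S$ we have $\alpha_v(\phi_v,\psi_v)\ge1/\kappa$, and the base changes of $\pi_v$ and $\sigma_v$ have conductor at most $\kappa$.

For example, let $(\pi_v,\sigma_v)$ range over a fixed finite set of tempered pairs with $\operatorname{Hom}_{H(F_v)}(\pi_v,\sigma_v)\ne0$. Then $\alpha_v\not\equiv0$ by [BP], so (H3) holds for suitable $K_f$, $\kappa$ and vectors. Under (H3) the analytic conductor is
$$
\mathcal C\asymp\prod_{v\mid\infty}\prod_{a,b}(1+|x_{v,a}-y_{v,b}|)^2.
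$$

**Theorem 5.1.** *Assume* (H1) *at every archimedean place,* (H2) *at $v_0$, and* (H3). *Then, with $T=T_{v_0}$,*
$$
L(\tfrac12,\pi\times\sigma^\vee)\ll d(\pi_\infty)\,T^{-\frac1{8n+12}}\,\mathcal C^{\varepsilon}.
$$

*Proof.* For $v\mid\infty$, choose vectors $w,u$, finite under the maximal compact subgroups, with $\langle\mathcal Fw,u\rangle\ne0$. Write $w=\iota\mathcal Fw+w'$. Then
$$
\langle\pi_v(h)w,w\rangle=\langle\sigma_v(h)\mathcal Fw,\mathcal Fw\rangle+\langle\pi_v(h)w',w'\rangle.
$$
The left side is square integrable on $H(F_v)$, by Harish-Chandra's bound for tempered matrix coefficients. So is the first term on the right, and hence so is the second.

The scalar product of two continuous, square integrable, positive definite functions is non-negative, by Godement's theorem [Di, Section 13.8]. Together with Schur orthogonality, this gives
$$
\alpha_v(w,u)\ge\frac{|\langle\mathcal Fw,u\rangle|^2}{d(\sigma_v)}.
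$$
From (2.3), (5.1) and (H3) we obtain
$$
L^S(\tfrac12,\pi\times\sigma^\vee)\ll d(\sigma_\infty)\,|P(\pi,\sigma)|^2\,L^S(1,\pi,\operatorname{Ad})\,L^S(1,\sigma,\operatorname{Ad}).
$$

The adjoint $L$-functions have tempered Euler products, and their conductors are bounded by a power of $\prod_vT_v\ll\mathcal C$. They are products of Asai and Rankin–Selberg $L$-functions, and are entire (see [GS] for the Asai factors). The Phragmén–Lindelöf principle therefore bounds their values at $1$ by $\mathcal C^\varepsilon$, exactly as in [Ne, proof of Corollary 1.2].

The Euler factors of $L(\frac12,\pi\times\sigma^\vee)$ at $S$ are bounded, by temperedness. Now the claim follows from Theorem 4.1. $\square$

Since $\mathcal C\ll T^{2n(n+1)}$ when the other places are bounded, we get the following.

**Corollary 5.2.** *In Theorem 5.1, suppose further that $T_v\le\kappa$ for $v\ne v_0$, and that $d(\pi_\infty)\ll\mathcal C^{1/4}$. Then*
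$$
L(\tfrac12,\pi\times\sigma^\vee)\ll\mathcal C^{1/4-\delta}\qquad\text{for every fixed }\ \delta<\frac1{8n(n+1)(2n+3)}.
$$

## 6 Individual cases

In this section $T_v\le\kappa$ for $v\ne v_0$, and we check the conditions at $v_0$ for holomorphic discrete series of ${\rm U}(p,q)$ with $p,q\ge1$.

We renumber the parameters in decreasing order, with $x_1,\dots,x_p$ attached to the positive basis vectors. The branching law [Ko, Lemma 8.8], together with the branching rule for ${\rm U}(p)\supset{\rm U}(p-1)$ and the Pieri rule, says that $\sigma$ occurs in $\pi$ exactly when it is holomorphic and
$$
x_1>y_1>x_2>\dots>y_{p-1}>x_p>x_{p+1}>y_p>x_{p+2}>\dots>x_N>y_n.
$$
Thus every gap $(x_{k+1},x_k)$ with $k\ne p$ contains one $y_b$, and $y_n$ lies below $x_N$.

**Proposition 6.1.** *Suppose that the following hold.*

1. *The three differences $x_p-x_{p+1}$, $x_{N-1}-x_N$ and $x_N-y_n$ are at least $T/\kappa$.*
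2. *For $b<n$, the distance from $y_b$ to each end of its gap is at least $1/\kappa$ times the length of the gap.*

*Then* (H1) *and* (H2) *hold with $\kappa^2$ in place of $\kappa$, and $d(\pi_\infty)\asymp\mathcal C^{1/4}$. Hence Corollary 5.2 applies under* (H3).

*Proof.* Conditions (H1) and (H2) hold with $i=N$. Put
$$
\Pi_k=\prod_{a\le k}(x_a-x_{k+1})\prod_{a>k}(x_k-x_a),\qquad\text{so that}\qquad\prod_{k=1}^n\Pi_k=\prod_{a<a'}(x_a-x_{a'})^2.
$$
If $y_b$ lies in the $k$-th gap, then (2) gives $\prod_a(1+|x_a-y_b|)\asymp\Pi_k$. By (1), both $\Pi_p$ and $\prod_a(1+|x_a-y_n|)$ are $\asymp T^N$. Multiplying these relations, we get $\mathcal C^{1/2}\asymp d(\pi_\infty)^2$. $\square$

The remaining gaps may have any lengths between $1$ and $T$, independently of each other. So the conductor drops in families of every signature with $n\ge2$. For $q=1$ it takes every order of magnitude between $T^{4n}$ and $T^{2n(n+1)}$.

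The smallest conductor occurs in the example (1.1). For $\pi_{v_0}=\mathcal H_\lambda(D)$ and $\sigma_{v_0}=\mathcal H_{\lambda+j}(D_1)$ with $\lambda>n$, we have, up to a common shift,
$$
x=\Big(\tfrac n2-1,\dots,-\tfrac n2;\ \tfrac n2-\lambda\Big),\qquad y=\Big(\tfrac{n-1}2-1,\dots,-\tfrac{n-1}2;\ \tfrac{n-1}2-\lambda-j\Big).
$$
For $j\asymp\lambda$, only $2n$ of the $n(n+1)$ differences $x_a-y_b$ are large. In this case $d(\pi_\infty)\asymp\lambda^n$, $d(\sigma_\infty)\asymp\lambda^{n-1}$ and $\mathcal C\asymp\lambda^{4n}$. Theorem 5.1 gives the following.

**Corollary 6.2.** *Let $\pi$ and $\sigma$ be cuspidal, everywhere tempered, and as in Section 2.2, and assume* (H3). *Suppose that at $v_0$ they are holomorphic of scalar weights $\lambda$ and $\lambda+j$ on ${\rm U}(n,1)$ and ${\rm U}(n-1,1)$, with $j\asymp\lambda$. Suppose that the other archimedean weights are bounded. Then*
$$
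L(\tfrac12,\pi\times\sigma^\vee)\ll\lambda^{\,n-\frac1{8n+12}+\varepsilon}\ll\mathcal C^{\frac14-\frac1{16n(2n+3)}+\varepsilon}.
$$

For $n=2$ this is a bound $\lambda^{2-1/28+\varepsilon}$ on ${\rm GL}(3)\times{\rm GL}(2)$, where convexity gives $\lambda^{2+\varepsilon}$.

In classical terms, let $f=\sum_lf_lz_n^l$ and $g$ be the $L^2$-normalized holomorphic eigenforms attached to $\pi$ and $\sigma$, with trivial weights at the other places. Then Theorem 4.1 and (1.1) give
$$
|\langle f_j,g\rangle|^2\ll\frac{(\lambda)_j}{j!}\,\lambda^{1-\frac1{8n+12}}\log\lambda\qquad(j\asymp\lambda).
$$

**Remark 6.3.** Three natural cases are not covered.

1. Scalar weights on ${\rm U}(p,q)$ with $p,q\ge2$ have no isolated parameter, so (H2) fails.
2. For bounded $j$ in (1.1), condition (H2) fails as well. Moreover $d(\pi_\infty)$ then exceeds $\mathcal C^{1/4}$ by a factor $\asymp\lambda^{1/2}$, so a small power saving would not give subconvexity.
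3. The anisotropy of $H$ is used both for the compactness of the support of $\Xi$ and in (2.1).
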